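\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbb I}
\newcommand{\eps}{\varepsilon}
\newcommand{\udiv}{\operatorname{div}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\br}{\bar\rho}
\newcommand{\bp}{\bar\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem*{remark}{Remark}

\title[Mean field limit with determinantal interactions]{Mean Field Limit with determinantal interactions and K\"ahler--Einstein metrics}
\author{Claude}
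\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the mean field limit for Brownian particles on a polarized complex manifold that interact through the logarithm of a Slater determinant, at every positive temperature and in every complex dimension $n\ge2$. The limit is a drift-diffusion equation coupled to the complex Monge--Amp\`ere equation. We show that it has global smooth solutions and that propagation of chaos holds uniformly in time. On canonically polarized manifolds this gives the dynamical construction of the K\"ahler--Einstein metric proposed by Berman and \"Onnheim, who solved its real analogue. The proof extends the modulated free energy of Bresch, Jabin and Wang to an interaction that is not a sum over pairs. The main new ingredient is a large deviation estimate, based on the Kac--Rice formula, which identifies the force felt by one particle.
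\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bresch, Jabin and Wang \cite{BJW} showed that weighting the relative entropy by the Gibbs equilibrium removes the most singular term from its time derivative. We use this idea to derive the mean field limit for the particle systems that arise in the probabilistic approach to K\"ahler--Einstein metrics.

Let $M$ be a compact connected complex manifold of dimension $n\ge2$. Let $L$ be a line bundle on $M$ with a smooth Hermitian metric $\|\cdot\|$ whose curvature $\omega$ is positive. Gradients, Laplacians and Brownian motions refer to the K\"ahler metric $\omega$, and $dx$ is its volume normalized to $1$. For a large integer $k$, let $s_1,\dots,s_N$ be an $L^2(dx)$-orthonormal basis of the space $H^0(kL)$ of holomorphic sections of $L^{\otimes k}$. Thus $N$ is of order $k^n$, and $N\to\infty$ means $k\to\infty$. For $X^N=(x_1,\dots,x_N)$ put
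\begin{equation}\label{UN}
U_N(X^N)=\frac1k\log\big\|\det\big(s_a(x_b)\big)_{a,b}\big\|^2 .
\end{equation}
Given $\beta>0$ and $V\in C^\infty(M)$, we study the system
\begin{equation}\label{sys}
dX_i=\big(\beta\,\nabla_{x_i}U_N-\nabla V(X_i)\big)\,dt+\sqrt2\,dB_i,\qquad i=1,\dots,N,
\end{equation}
driven by independent Brownian motions on $M$.

The simplest example is $M=\mathbb P^n$ with $L=\mathcal O(1)$, where \eqref{UN} is a Vandermonde determinant in $n$ variables. For $n=1$ it would factorize and give the planar Coulomb gas. For $n\ge2$ it does not factorize. The force then blows up whenever the $N$ points come close to a common hypersurface of degree $k$, and the empirical measure does not detect this event.

Write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega_\varphi=\omega+dd^c\varphi$ and $\MA(\varphi)=\omega_\varphi^n/\int_M\omega^n$. Our goal is to show that \eqref{sys} converges to
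\begin{equation}\label{MF}
\begin{split}
&\partial_t\br=\Delta\br+\udiv\big(\br\,\nabla(V-\beta\bp)\big),\qquad \br|_{t=0}=\br^0,\\
&\MA(\bp)=\br\,dx,\qquad \omega_{\bp}>0,\qquad \textstyle\int\bp\,dx=0 .
\end{split}
\end{equation}
By the theorem of Aubin and Yau \cite{Au,Yau}, there is a unique smooth $\varphi_\infty$ with $\omega_{\varphi_\infty}>0$ and
\begin{equation}\label{AY}
\MA(\varphi_\infty)=e^{\beta\varphi_\infty-V}dx=:\br_\infty\,dx .
\end{equation}
The density $\br_\infty$ is a stationary solution of \eqref{MF}. The guiding case is that of an ample canonical bundle, with $L=K_M$, $\beta=1$ and $V$ chosen so that $\operatorname{Ric}\omega+\omega=-dd^cV$. Then $\omega_{\varphi_\infty}$ is the K\"ahler--Einstein metric of $M$, and \eqref{MF} is the Wasserstein gradient flow of Mabuchi's K-energy.

We work with the joint law $\rho_N$ of the particles, which solves the Liouville equation
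\begin{equation}\label{liou}
\partial_t\rho_N=\sum_i\udiv_{x_i}\Big(\rho_N\nabla_{x_i}\log\frac{\rho_N}{G_N}\Big),\qquad G_N=e^{\beta U_N-\sum_iV(x_i)} .
\end{equation}
Its marginal of rank $j$ is denoted by $\rho_{N,j}$. The following statement is a consequence of our main result, Theorem \ref{main}.

\begin{theorem}\label{chaos}
Let $\beta>0$, let $\br^0$ be a smooth positive probability density, and let $\rho_N(0)=(\br^0)^{\otimes N}$. Then \eqref{MF} has a unique global smooth positive solution, which converges exponentially fast to $\br_\infty$ in $L^1$. For every fixed $j$,
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\ \|\rho_{N,j}(t)-\br(t)^{\otimes j}\|_{L^1(M^j)}=0 .
\]
\end{theorem}

In particular, independent points evolved by \eqref{sys} sample the K\"ahler--Einstein volume to accuracy $\eps$ after a time $O(\log(1/\eps))$, for all large $N$. We do not obtain a rate in $N$.

At equilibrium, Berman \cite{Be} proved a large deviation principle for the Gibbs measures proportional to $G_N$, and hence their concentration on $\br_\infty$. The dynamical picture was put forward by Berman and \"Onnheim \cite{BO}. They established it in a real analogue attached to toric varieties, where the determinant is replaced by a permanent. Their proof uses a one-sided bound on the Hessian of the energy, which fails for \eqref{UN}. To our knowledge the complex case had remained open for every $n\ge2$.

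For singular pair interactions much more is known. We refer to \cite{FHM,JW,Se,BJW}, and to \cite{LL,NS} for recent progress. These works use that the force is a linear function of the empirical measure. Here even the identification of the force is part of the problem, and in the limit it depends on the density in a fully nonlinear way.

Section \ref{sec2} introduces the modulated free energy, states the main theorem and reduces it to a static statement, Proposition \ref{force}. That proposition is proved in Section \ref{sec3}. The appendix lists the results we quote from complex geometry and proves global existence for \eqref{MF}.

\section{Modulated free energy and main result}\label{sec2}

\subsection{The weighted relative entropy}
We write $H(\cdot|\cdot)$ for the relative entropy, $I(f)=\int|\nabla f|^2/f$ for the Fisher information, and $\mu_N=\frac1N\sum_i\delta_{x_i}$. Expectation under $\rho_N(t)$ is denoted by $\E_t$. Absolutely continuous measures are identified with their densities. Constants may depend on the data and on a time horizon $T$, but not on $k$ unless this is indicated.

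A \emph{K\"ahler potential} is a smooth $\varphi$ with $\omega_\varphi>0$. The Monge--Amp\`ere energy $\cE$ is the primitive of $\MA$ with $\cE(0)=0$. The energy of a probability measure $\nu$ is
\[
\cW(\nu)=\sup\Big\{\cE(\varphi)-\int\varphi\,d\nu:\ \varphi\text{ a K\"ahler potential}\Big\}.
\]
Let $\cS$ be the set of $\omega$-plurisubharmonic ($\omega$-psh) functions with supremum $0$, with the $L^1$ topology. If $\nu\in L^p$ for some $p>1$, we denote by $\varphi_\nu\in\cS$ the solution of $\MA(\varphi_\nu)=\nu$. The properties (A1)--(A4) used below are stated in Section \ref{facts}.

Set $\br_N=\br^{\otimes N}$ and $G_{\br_N}=\exp\big(\sum_i(\beta\bp-V)(x_i)-\beta N\cE(\bp)\big)$. Following \cite{BJW}, the modulated free energy is
\begin{equation}\label{EN}
E_N=\frac1N\int_{M^N}\rho_N\log\Big(\frac{\rho_N}{G_N}\,\frac{G_{\br_N}}{\br_N}\Big)=\cH_N+\beta\,\cK_N,
\end{equation}
where
\[
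\cH_N=\frac1NH(\rho_N|\br_N),\qquad \cK_N=\E_t\Big[\int\bp\,d\mu_N-\frac{U_N}N\Big]-\cE(\bp).
\]
The derivative of $\cH_N$ alone involves $\Delta U_N$, which has a singular part carried by the zero set of the determinant. The weight $G_N$ cancels this term, and only first derivatives of $U_N$ remain.

The quantity $\cK_N$ is asymptotically nonnegative. Indeed, (A3) and Hadamard's inequality give, for each K\"ahler potential $\varphi$ and uniformly on $M^N$,
\begin{equation}\label{had}
\frac{U_N}N\le\int\varphi\,d\mu_N-\cE(\varphi)+o(1).
\end{equation}
The error is uniform on sets of K\"ahler potentials that are compact in $C^0$. Hence $\cK_N\ge-o(1)$ uniformly on $[0,T]$.

\subsection{The main theorem}
Freezing $x_2,\dots,x_N$ in the determinant produces a holomorphic section $\ell$ in the remaining variable. It vanishes at $x_2,\dots,x_N$, and for almost every configuration it is not identically zero. We put
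\begin{equation}\label{uN}
m_N=\sup_M\frac1k\log\|\ell\|^2,\qquad u_N=\frac1k\log\|\ell\|^2-m_N\in\cS .
\end{equation}
Then $U_N=m_N+u_N(x_1)$, so $u_N$ is the potential felt by the first particle.

\begin{theorem}\label{main}
Under the assumptions of Theorem \ref{chaos}, the system \eqref{sys} has a unique global solution, and \eqref{MF} has a unique global smooth positive solution. For every $T>0$, as $N\to\infty$,
\begin{equation}\label{m1}
\sup_{t\le T}\big(\cH_N(t)+|\cK_N(t)|\big)\to0,\qquad \int_0^T\E_t\|u_N-\varphi_{\br(t)}\|_{L^1}\,dt\to0 .
\end{equation}
Moreover there are $C,c>0$, independent of $T$, such that
\begin{equation}\label{m2}
H(\br(T)|\br_\infty)+\limsup_{N\to\infty}\ \sup_{t\ge T}\ \frac1NH\big(\rho_N(t)|\br_\infty^{\otimes N}\big)\le Ce^{-cT}.
\end{equation}
\end{theorem}

Theorem \ref{chaos} follows from the subadditivity of entropy and Pinsker's inequality: use \eqref{m1} for $t\le T$, use \eqref{m2} for $t\ge T$, and let $T\to\infty$.

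\begin{remark}
The current $\omega+dd^cu_N$ is $1/k$ times the current of integration on $\{\ell=0\}$. So \eqref{m1} also recovers the evolving K\"ahler form $\omega_{\bp(t)}$ from the hypersurface that passes through $N-1$ of the particles.
\end{remark}

\subsection{Proof of Theorem \ref{main}: the main steps}
The assertions on \eqref{MF} are proved in Proposition \ref{global}. Throughout we write
\[
a=\log\br+V-\beta\bp,\qquad\text{so that}\qquad\partial_t\br=\udiv(\br\,\nabla a).
\]

\medskip
$\bullet$ {\em Step 1: The evolution of $E_N$.}
We keep the dissipation in a dual form. A \emph{cylindrical field} $\xi(t,\nu,x)$ is a finite sum of terms $\chi(t,\int g_1d\nu,\dots,\int g_pd\nu)\,\zeta(x)$, where the functions $\chi,g_j$ and the vector field $\zeta$ are smooth. With $F_i=\nabla_{x_i}U_N-\nabla\bp(x_i)$, define
\begin{align*}
\cR_N&=\frac1N\sum_i\nabla a(x_i)\cdot F_i+\int\partial_t\bp\,d(\mu_N-\br),\\
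\cD_N(\xi)&=-\frac1N\sum_i\Big[2\udiv_x\xi+2\,\xi\cdot(\nabla\log\br+\beta F_i)+|\xi|^2\Big](t,\mu_N,x_i).
\end{align*}

\begin{Prop}\label{evol}
The system \eqref{sys} has a unique global solution, and
\begin{equation}\label{apriori}
\rho_N(t)\le C^N\ \text{ for }t\le T,\qquad \int_0^TI(\rho_N(t))\,dt\le CN .
\end{equation}
For every cylindrical field $\xi$ and every $t\le T$,
\begin{equation}\label{mfe}
E_N(t)\le E_N(0)+\int_0^t\E_s\big[\beta\cR_N-\cD_N(\xi)\big]\,ds+\frac{C_\xi}N .
\end{equation}
If $(\br,\bp)$ is replaced by $(\br_\infty,\varphi_\infty)$ in \eqref{EN}, the resulting quantity $E_N^\infty$ is nonincreasing in time.
\end{Prop}

This is proved in Sections \ref{smooth} and \ref{singular}.

\medskip
$\bullet$ {\em Step 2: Identification of the force.}
For pair interactions, $\cR_N$ is an explicit quadratic expression in $\mu_N-\br$. The next proposition replaces that formula, and is the main technical result of the paper. It does not involve the dynamics.

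\begin{Prop}\label{force}
Let $\rho_N(t)$, $t\in[0,T]$, be symmetric probability densities satisfying \eqref{apriori}. Draw $\tau$ uniformly in $[0,T]$, then draw $X^N$ with law $\rho_N(\tau)$, and write $\E$ for the resulting expectation.

Then the variables $e_N=U_N/N$ are uniformly integrable, and $\E|\nabla_{x_1}U_N|^{3/2}\le C$. If $(\tau,\mu_N,u_N,e_N)$ converges in law to $(\tau,\nu,u,e)$ along a subsequence, then
\[
\E\Big[I(\nu)+\int|\nabla u|\,d\nu\Big]<\infty,\qquad u=\varphi_\nu\ \text{ and }\ e=-\cW(\nu)\quad\text{a.s.}
\]
Along that subsequence, for every $t\le T$ and every continuous vector field $\xi(\tau,\nu,x)$,
\begin{equation}\label{forcelim}
\E\Big[\ind_{\tau\le t}\frac1N\sum_i\xi(\tau,\mu_N,x_i)\cdot\nabla_{x_i}U_N\Big]\to\E\Big[\ind_{\tau\le t}\int\xi\cdot\nabla\varphi_\nu\,d\nu\Big].
\end{equation}
\end{Prop}

The spaces $\mathcal P(M)$ and $\cS$ are compact, so every subsequence has a further subsequence of this kind.

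Apply the proposition first to the constant family $(\br^0)^{\otimes N}$. Then $\nu=\br^0$, so $\E_0e_N\to-\cW(\br^0)$. Since $\cW(\br)=\cE(\bp)-\int\bp\,\br$, we obtain
\begin{equation}\label{init}
E_N(0)\to0 .
\end{equation}

Now apply it to the law of \eqref{sys}, and fix a convergent subsequence. With $\br$, $\bp$ and $a$ evaluated at time $\tau$, set
\[
\psi=\varphi_\nu-\bp,\qquad f=\nu/\br,\qquad v=\nabla\log f-\beta\nabla\psi .
\]
Then $\E\int|v|\,d\nu<\infty$. By \eqref{mfe}, \eqref{forcelim}, \eqref{init} and an integration by parts,
\begin{equation}\label{limineq}
\limsup_NE_N(t)\le T\,\E\big[\ind_{\tau\le t}\big(\beta\cR(\nu)-\cD(\nu,\xi)\big)\big],
\end{equation}
where
\[
\cR(\nu)=\int\nabla a\cdot\nabla\psi\,d\nu+\int\partial_t\bp\,d(\nu-\br),\qquad
\cD(\nu,\xi)=\int(2\,\xi\cdot v-|\xi|^2)\,d\nu .
\]
Inequality \eqref{limineq} extends to every bounded measurable field $\xi(\tau,\nu,x)$. Indeed, by the Lusin and Stone--Weierstrass theorems, such a field is a limit of uniformly bounded cylindrical fields in $L^1$ of the finite measure $(1+|v|)\,\nu(dx)\,\mathbb P(d\tau,d\nu)$.

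\medskip
$\bullet$ {\em Step 3: The bound on the right-hand side.}
The macroscopic counterpart of $E_N$ is
\[
\cF(\nu)=H(\nu|\br)+\beta\,\cW(\nu|\br),\qquad \cW(\nu|\br)=\cW(\nu)+\int\bp\,d\nu-\cE(\bp)\ge0 .
\]

\begin{lemma}\label{comm}
Let $I(\nu)<\infty$ and $\xi_\nu=-\frac12(1-2/f)_+\nabla a$. Then, uniformly on $[0,T]$,
\[
\beta\,\cR(\nu)-\cD(\nu,\xi_\nu)\le C\,\cF(\nu).
\]
\end{lemma}

The proof is in Section \ref{commproof}. Setting $y(t)=T\,\E[\ind_{\tau\le t}\cF(\nu)]$, we deduce from \eqref{limineq} that
\begin{equation}\label{up}
\limsup_NE_N(t)\le C\,y(t).
\end{equation}

\medskip
$\bullet$ {\em Step 4: Coercivity of $E_N$ in the limit.}
We claim that
\begin{equation}\label{low}
y(t)\le\liminf_N\int_0^tE_N(s)\,ds .
\end{equation}
By Proposition \ref{force}, $\int_0^t\cK_N\,ds$ converges to $T\,\E[\ind_{\tau\le t}\cW(\nu|\br)]$. For the entropy, take continuous functions $g_1=0,g_2,\dots,g_p$ and put
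\[
\Phi(s,\nu)=\max_j\Big(\int g_j\,d\nu-\log\int e^{g_j}\br(s)\Big).
\]
Since $\int e^{N\Phi(s,\mu_N)}\br_N(s)\le p$, the Gibbs variational principle gives $\E_s\Phi(s,\mu_N)\le\cH_N(s)+\frac1N\log p$. Let $N\to\infty$, and then let the $g_j$ exhaust a dense subset of $C(M)$. The function $\Phi$ increases to $H(\nu|\br(s))$, which proves \eqref{low}.

\medskip
$\bullet$ {\em Step 5: Conclusion on $[0,T]$.}
The moment bound in Proposition \ref{force} and H\"older's inequality give
\begin{equation}\label{equi}
\int_t^{t'}\E_s|\cR_N|\,ds\le C|t'-t|^{1/3}.
\end{equation}
By \eqref{mfe} with $\xi=0$, the functions $E_N$ are thus bounded above on $[0,T]$, uniformly in $N$. Fatou's lemma, \eqref{up} and \eqref{low} now show that $y$ is bounded and that $y(t)\le C\int_0^ty$. Hence $y=0$, that is, $\nu=\br(\tau)$ almost surely.

It follows that $\cR(\nu)=0$, so $\int_0^t\E_s\cR_N\,ds\to0$. The convergence is uniform in $t$ by \eqref{equi}. Using \eqref{mfe} with $\xi=0$ again, we get $\sup_{t\le T}E_N\le o(1)$. As $\cH_N\ge0$ and $\cK_N\ge-o(1)$, this is the first limit in \eqref{m1}. The second follows from $u=\varphi_{\br(\tau)}$. Since the subsequence was arbitrary, both limits hold for the whole sequence.

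\medskip
$\bullet$ {\em Step 6: Large times.}
Let $F(\nu)=\int\nu(\log\nu+V)+\beta\cW(\nu)$ be the free energy. Then $F(\br)=\int a\,\br+\beta\cE(\bp)$ and $F(\br_\infty)=\beta\cE(\varphi_\infty)$. Comparing the two weights in \eqref{EN} and using \eqref{m1}, we find
\[
E_N^\infty(T)=E_N(T)+\E_T\int a\,d\mu_N+\beta\cE(\bp(T))-\beta\cE(\varphi_\infty)\ \longrightarrow\ F(\br(T))-F(\br_\infty).
\]
By Proposition \ref{global}, the limit is at most $Ce^{-cT}$ and at least $H(\br(T)|\br_\infty)$. For $t\ge T$, \eqref{had} and the monotonicity of $E_N^\infty$ give
\[
\frac1NH(\rho_N(t)|\br_\infty^{\otimes N})\le E_N^\infty(t)+o(1)\le E_N^\infty(T)+o(1),
\]
with an error that does not depend on $t$. This proves \eqref{m2}. \qed

\subsection{The modulated free energy for a smooth interaction}\label{smooth}
Suppose that $U_N$ is replaced everywhere by a smooth function. Then $\rho_N$ is smooth and positive. Put $A=\sum_ia(x_i)$ and $\Psi=G_Ne^A$, so that
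\[
NE_N=\int\rho_N\log\frac{\rho_N}\Psi-\beta N\cE(\bp),\qquad \nabla_{x_i}\log\Psi=\nabla\log\br(x_i)+\beta F_i .
\]
Let $D=\E_t|\nabla\log(\rho_N/\Psi)|^2$. By \eqref{liou} and two integrations by parts,
\begin{align*}
\frac d{dt}\int\rho_N\log\frac{\rho_N}\Psi
&=-D-\E_t\Big[\nabla A\cdot\nabla\log\frac{\rho_N}\Psi+\partial_tA\Big]\\
&=-D+\E_t\big[\Delta A+\nabla A\cdot\nabla\log\Psi-\partial_tA\big].
\end{align*}
We have $\partial_ta=\Delta a+\nabla a\cdot\nabla\log\br-\beta\partial_t\bp$ and $\frac d{dt}\cE(\bp)=\int\partial_t\bp\,\br$. Therefore
\begin{equation}\label{exact}
\frac{d}{dt}E_N=-\frac DN+\beta\,\E_t\cR_N .
\end{equation}
For $\Xi_i=\xi(t,\mu_N,x_i)$ we have $D\ge\E_t[2\,\Xi\cdot\nabla\log(\rho_N/\Psi)-|\Xi|^2]$. Integrate the term containing $\nabla\rho_N$ by parts, and note that $\udiv_{x_i}\Xi_i=(\udiv_x\xi)(t,\mu_N,x_i)+O(1/N)$. This gives $D/N\ge\E_t\cD_N(\xi)-C_\xi/N$, and \eqref{mfe} follows. For the stationary solution $\cR_N=0$, so \eqref{exact} also gives the monotonicity of $E_N^\infty$.

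\subsection{The singular interaction: proof of Proposition \ref{evol}}\label{singular}
Away from the zero set of the determinant, $U_N$ is smooth and $\Delta_{x_i}U_N$ equals a constant $-c_0$ that does not depend on $k$. There, the generator of \eqref{sys} applied to $-U_N$ equals
\[
c_0N-\beta|\nabla U_N|^2+\sum_i\nabla V(x_i)\cdot\nabla_{x_i}U_N\le CN .
\]
The function $-U_N$ is bounded below and tends to $+\infty$ on the zero set. The usual stopping argument shows that this set is never reached, so the solution is global and unique.

Let $U^\eps=\chi_\eps(U_N)$, where $\chi_\eps$ is smooth, convex, constant near $-\infty$, and equal to the identity on $[-1/\eps,\infty)$. Then $U^\eps$ is smooth and $\Delta_{x_i}U^\eps\ge-c_0$. Moreover $U^\eps\to U_N$ in $W^{1,1}(M^N)$, since $U_N$ is quasi-psh on $M^N$.

The drift $b^\eps$ associated with $U^\eps$ satisfies $\udiv b^\eps\ge-CN$. By the maximum principle, the corresponding law satisfies $\rho_N^\eps(t)\le\|\br^0\|_\infty^Ne^{CNt}$. Also
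\[
\frac d{dt}\int\rho_N^\eps\log\rho_N^\eps=-I(\rho_N^\eps)-\int\rho_N^\eps\udiv b^\eps\le-I(\rho_N^\eps)+CN .
\]
So \eqref{apriori} holds for $\rho_N^\eps$, uniformly in $\eps$.

The regularized process coincides with \eqref{sys} until $U_N$ reaches $-1/\eps$. Hence, for fixed $N$, $\rho_N^\eps(t)\to\rho_N(t)$ in $L^1$ with a uniform $L^\infty$ bound. The bounds \eqref{apriori} pass to the limit by lower semicontinuity. The entropies converge, and the remaining terms of \eqref{mfe} are affine in $U^\eps$ and $\nabla U^\eps$, so they converge too. The same argument applies to $E_N^\infty$. \qed

\subsection{The commutator: proof of Lemma \ref{comm}}\label{commproof}
By Sobolev's inequality $\nu\in L^{n/(n-1)}$, so $\psi$ is bounded by (A2). The integrations by parts below are those of Bedford--Taylor theory. Write $\omega_0=\omega_{\bp}$ and $\omega_1=\omega_{\varphi_\nu}$, and divide all integrals of $(n,n)$-forms by $\int\omega^n$. The numbers
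\[
Q_j=\int d\psi\wedge d^c\psi\wedge\omega_0^j\wedge\omega_1^{n-1-j},\qquad0\le j\le n-1,
\]
are nonnegative. The classical formula for Aubin's functional $I-J$ (see \cite{BBGZ}) reads
\begin{equation}\label{IJ}
\cW(\nu|\br)=\cE(\varphi_\nu)-\cE(\bp)-\int\psi\,d\nu=\sum_j\frac{n-j}{n+1}\,Q_j .
\end{equation}
In particular $\|\nabla\psi\|_{L^2}^2\le CQ_{n-1}\le C\,\cW(\nu|\br)$.

Differentiating $\MA(\bp)=\br\,dx$ in time gives
\[
\int\nabla a\cdot\nabla\psi\,\br=-\int\psi\,\partial_t\br=-n\int\partial_t\bp\;dd^c\psi\wedge\omega_0^{n-1}.
\]
Moreover $\omega_1^n-\omega_0^n-n\,dd^c\psi\wedge\omega_0^{n-1}=(dd^c\psi)^2\wedge\Theta$, where
\[
\Theta=\sum_{j=0}^{n-2}(n-1-j)\,\omega_1^j\wedge\omega_0^{n-2-j}.
\]
The terms of $\cR(\nu)$ that are linear in $\psi$ therefore cancel, and
\[
\cR(\nu)=\int(f-1)\nabla a\cdot\nabla\psi\,\br-\int d\psi\wedge d^c\psi\wedge dd^c\partial_t\bp\wedge\Theta .
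\]
Since $\pm dd^c\partial_t\bp\le C\omega_0$, the last integral is at most $C\,\cW(\nu|\br)$ in absolute value, by \eqref{IJ}.

In the first integral, split $f-1=\min(f-1,1)+(f-2)_+$. Both $\min(f-1,1)^2$ and $(f-2)_+$ are bounded by $C(f\log f-f+1)$. By Cauchy--Schwarz, the first part contributes at most $C\|\nabla\psi\|_{L^2}H(\nu|\br)^{1/2}\le C\cF(\nu)$.

For the second part we use the dissipation. Let $\lambda(f)=(1-2/f)_+$ and $\Lambda(f)=\int_0^f\lambda\le(f-2)_+$. Since $\beta\nabla\psi=\nabla\log f-v$,
\begin{align*}
\beta\int(f-2)_+\nabla a\cdot\nabla\psi\,\br
&=\int\nabla\Lambda(f)\cdot\nabla a\,\br+2\int\xi_\nu\cdot v\,d\nu\\
&=-\int\Lambda(f)\udiv(\br\nabla a)+\int|\xi_\nu|^2d\nu+\cD(\nu,\xi_\nu).
\end{align*}
The first two terms on the last line are bounded by $C\int(f-2)_+\br\le CH(\nu|\br)$. \qed

\section{Large deviation estimates for the determinant}\label{sec3}

This section proves Proposition \ref{force}. Inequality \eqref{had} shows that $e\le-\cW(\nu)$, and our aim is the opposite bound
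\begin{equation}\label{aim}
e\ge\int u\,d\nu-\cE(u).
\end{equation}
The two together force $u$ to maximize $\cE(u)-\int u\,d\nu$, and thus to solve $\MA(u)=\nu$.

Section \ref{basic} gives an exponential estimate that involves the derivative of $\ell$ at the particles. Section \ref{nondeg} shows that this derivative is not much smaller than $\ell$ is nearby. The Fisher information enters through the one-particle bounds of Section \ref{onep}.

\subsection{An exponential estimate from the Kac--Rice formula}\label{basic}
For a K\"ahler potential $\varphi$, let $\|s\|_\varphi^2=\int\|s\|^2e^{-k\varphi}dx$, and let $\Gamma_\varphi$ be the Gram determinant of $s_1,\dots,s_N$ for this norm. At a zero of $s$, the derivative $\nabla s$ is intrinsically defined, and $\|\nabla s\|$ denotes its operator norm.

\begin{Prop}\label{KR}
If $kL$ is very ample, then for every K\"ahler potential $\varphi$,
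\[
\int_{M^{N-1}}\Gamma_\varphi\,\frac{\prod_{i=2}^N\|\nabla\ell(x_i)\|^2}{\|\ell\|_\varphi^{2N}}\,dx_2\cdots dx_N\le(Ck)^N .
\]
\end{Prop}

\begin{proof}
Let $\tilde\ell$ be defined as $\ell$, but with a basis that is orthonormal for $\|\cdot\|_\varphi$. Up to a phase, $\tilde\ell=\Gamma_\varphi^{-1/2}\ell$. The integrand is therefore $\prod_i\|\nabla\tilde\ell(x_i)\|^2/\|\tilde\ell\|_\varphi^{2N}$.

Let $s$ be a standard complex Gaussian section for $\|\cdot\|_\varphi$, and consider the Gaussian field
\[
Y(x_2,\dots,x_N)=(s(x_2),\dots,s(x_N))
\]
on the open set $\Omega$ where $\ell\not\equiv0$. The coefficients of $\tilde\ell$ in the orthonormal basis are the maximal minors of the evaluation matrix. By the Cauchy--Binet formula, the covariance of $Y$ has determinant $\|\tilde\ell\|_\varphi^2$. So the density of $Y$ at $0$ is $\pi^{1-N}\|\tilde\ell\|_\varphi^{-2}$.

At a zero of $Y$ its derivative is block diagonal, with normal Jacobian $\prod_i\|\nabla s(x_i)\|^2$. By Bertini's theorem this Jacobian almost surely vanishes at no zero. Conditionally on $Y=0$ we have $s=\zeta\tilde\ell/\|\tilde\ell\|_\varphi$, where $\zeta$ is a standard complex Gaussian, and $\E|\zeta|^{2(N-1)}=(N-1)!$.

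The Kac--Rice formula \cite[Theorem 6.8]{AW} states that the expected volume of the zero set of such a field is the integral of its density at $0$ times the conditional expectation of its normal Jacobian. Applied in local trivializations, it gives
\[
\E\operatorname{vol}\big(\{s=0\}^{N-1}\cap\Omega\big)=\frac{(N-1)!}{\pi^{N-1}}\int_\Omega\frac{\prod_i\|\nabla\tilde\ell(x_i)\|^2}{\|\tilde\ell\|_\varphi^{2N}}\,d\mathrm{vol}.
\]
By Wirtinger's theorem, the hypersurface $\{s=0\}$ has volume $ck$, where $c$ depends only on $(M,\omega)$. So the left-hand side is at most $(ck)^{N-1}$.
\end{proof}

\begin{remark}
On $\mathbb P^1$ the integrand is, up to normalization, the joint density of the zeros of a Gaussian polynomial. Zeitouni and Zelditch \cite{ZZ} used it to prove a large deviation principle for those zeros. Kac--Rice formulas for holomorphic sections were developed in \cite{BSZ}. We use the formula in the opposite direction: the points are given, and it constrains the section through them.
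\end{remark}

\subsection{Nondegeneracy of the section at the particles}\label{nondeg}
For $u\in L^1(M)$ let $u_\delta(x)$ be the average of $u$ over the ball $B(x,\delta)$. Here $0<\delta\le\delta_0$, where $\delta_0\le1$ is fixed and smaller than the injectivity radius.

\begin{lemma}\label{pencil}
There is a function $\eps(\delta)$, tending to $0$ as $\delta\to0$ and independent of $k$, with the following property. Let $\sigma_0,\sigma_1\in H^0(kL)$ be linearly independent, and set
\begin{gather*}
\Phi(y,x)=\frac1k\log\|\sigma_0(y)\sigma_1(x)-\sigma_1(y)\sigma_0(x)\|^2,\\
w=\frac1k\log\|\sigma_1\nabla\sigma_0-\sigma_0\nabla\sigma_1\|^2 .
\end{gather*}
Then $r(x)=\big(\Phi(\cdot,x)_\delta(x)-w(x)\big)_+$ satisfies $\|r\|_{L^n}\le\eps(\delta)$.
\end{lemma}

\begin{proof}
The Wronskian $\mathsf W=\sigma_1\nabla\sigma_0-\sigma_0\nabla\sigma_1$ is a nonzero holomorphic section of $T^*M\otimes L^{\otimes 2k}$. Hence $w/C$ is $\omega$-psh for some $C$ independent of $k$. With $|\sigma|^2=\|\sigma_0\|^2+\|\sigma_1\|^2$, the function $h=\frac1k\log|\sigma|^2$ is $\omega$-psh. So $\|\nabla h\|_{L^1}\le C$ by (A1).

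Consider the meromorphic map $[\sigma_0:\sigma_1]$ to $\mathbb P^1$. For the Fubini--Study metric, its derivative has norm $\|\mathsf W\|/|\sigma|^2$, and the sine of the distance between the images of $x$ and $y$ is $e^{k\Phi(y,x)/2}/(|\sigma(x)||\sigma(y)|)$. We bound this distance by the length of the image of the geodesic $[x,y]$. For $y\in B(x,\delta)$ this gives
\begin{equation}\label{path}
\begin{split}
\Phi(y,x)&\le\sup_{\bar B(x,\delta)}w+h(x)+h(y)-2\inf_{[x,y]}h\\
&\le\sup_{\bar B(x,\delta)}w+2\int_{[x,y]}|\nabla h| .
\end{split}
\end{equation}
If $|\sigma|$ vanishes somewhere on the geodesic, the last integral is taken to be infinite. Average over $y\in B(x,\delta)$ and integrate in $x$. Since the geodesic flow preserves the Liouville measure, the last term contributes at most $C\delta\|\nabla h\|_{L^1}$. Thus
\[
\|r\|_{L^1}\le C\delta+C\sup_{u\in\cS}\int\Big(\sup_{\bar B(x,\delta)}u-u(x)\Big)dx .
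\]
By (A1) and Fatou's lemma, the integral on the right is upper semicontinuous on the compact set $\cS$. For each $u$ it decreases to $0$ as $\delta\downarrow0$. By Dini's lemma the convergence is uniform, so $\|r\|_{L^1}\to0$ uniformly in $k,\sigma_0,\sigma_1$.

It remains to bound $r$ in $L^{2n}$. The function $\Phi$ is $(\omega\oplus\omega)$-psh on $M\times M$, so $\|\Phi-\sup\Phi\|_{L^1}\le C$. Averaging \eqref{path} with $\delta=\delta_0$ then gives $\sup\Phi\le\sup w+C$. Hence $r\le C+\sup w-w$, which is bounded in $L^{2n}$ by (A1). Interpolation between $L^1$ and $L^{2n}$ concludes the proof.
\end{proof}

\subsection{One-particle estimates}\label{onep}

\begin{lemma}\label{hardy}
Let $g$ be a probability density on $M$ with $J=1+I(g)<\infty$. For $u\in\cS$ and $\theta>0$ let $u^\theta=e^{\theta\Delta}u$. Then
\[
\|g\|_{L^{n/(n-1)}}\le CJ,\qquad\int|\nabla u|^{3/2}g\le CJ,\qquad\int|\nabla u-\nabla u^\theta|\,g\le\eps'(\theta)J,
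\]
where $\eps'(\theta)\to0$ as $\theta\to0$, uniformly in $u$ and $g$.
\end{lemma}

\begin{proof}
The first bound is Sobolev's inequality for $\sqrt g$. The function $u^\theta$ is smooth and nonpositive, satisfies $\Delta u^\theta\ge-C$, and is bounded in every $L^p$, uniformly in $\theta$ and $u$. So $h=-\log(1-u^\theta)$ satisfies $\Delta h\ge|\nabla h|^2-C$. Testing against $g$ gives
\[
\int|\nabla h|^2g\le C+\Big(I(g)\int|\nabla h|^2g\Big)^{1/2},
\]
and hence $\int|\nabla h|^2g\le CJ$. By the first bound, $\int(1-u^\theta)^6g\le CJ$. Since $\nabla u^\theta=(1-u^\theta)\nabla h$, H\"older's inequality yields $\int|\nabla u^\theta|^{3/2}g\le CJ$. Fatou's lemma gives the same bound for $u$.

Finally let $Z=|\nabla u-\nabla u^\theta|$. As $\cS$ is compact in $W^{1,1}$, $\|Z\|_{L^1}\to0$ uniformly in $u$. We have $\int Z^{1/n}g\le C\|Z\|_{L^1}^{1/n}J$ and $\int Z^{3/2}g\le CJ$, and we interpolate between these two bounds.
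\end{proof}

Let $g_i$ be the conditional density of $x_i$ given $\tau$ and all the other particles. By symmetry and \eqref{apriori},
\begin{equation}\label{cond}
\E\,I(g_i)=\frac1{NT}\int_0^TI(\rho_N(t))\,dt\le C .
\end{equation}
The use of the Fisher information as a source of compactness for singular forces goes back to \cite{FHM}.

\subsection{Proof of Proposition \ref{force}}\hfill

\medskip
$\bullet$ {\em Step 1: Consequences of the Fisher information bound.}
The function $u_N$ does not depend on $x_1$. So Lemma \ref{hardy}, (A1) and \eqref{cond} give
\begin{equation}\label{mom}
\begin{gathered}
\E|u_N(x_1)|+\E|\nabla u_N(x_1)|^{3/2}\le C,\\
\E|\nabla u_N(x_1)-\nabla u_N^\theta(x_1)|\le C\eps'(\theta).
\end{gathered}
\end{equation}
In particular $\E|e_N-m_N/N|\le C/N$.

Let $(\tau,\nu)$ be a limit in law of $(\tau,\mu_N)$, and let $\xi$ be a cylindrical field. Integrating by parts at fixed $N$, using \eqref{apriori}, and passing to the limit gives
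\[
\Big|\E\int\udiv_x\xi\,d\nu\Big|\le C\Big(\E\int|\xi|^2d\nu\Big)^{1/2}.
\]
By the Riesz representation theorem, $\nabla\nu=z\,\nu$ almost surely, for a field $z$ with $\E\int|z|^2d\nu\le C$. Hence $\E I(\nu)\le C$, and almost surely $\nu\in L^{n/(n-1)}$.

\medskip
$\bullet$ {\em Step 2: Reduction to a pencil.}
For $i\ge2$ define
\[
r_i=\Big(m_N+(u_N)_\delta(x_i)-\frac1k\log\|\nabla\ell(x_i)\|^2\Big)_+ .
\]
Freeze all the particles except $x_1=y$ and $x_i=x$. The determinant is then the contraction of a volume form with $N-2$ fixed vectors, which is a decomposable $2$-form. For almost every choice of the frozen particles it therefore equals $\sigma_0(y)\sigma_1(x)-\sigma_1(y)\sigma_0(x)$, with $\sigma_0,\sigma_1$ linearly independent.

In the notation of Lemma \ref{pencil}, we have $m_N+u_N=\Phi(\cdot,x_i)$ and $\frac1k\log\|\nabla\ell(x_i)\|^2=w(x_i)$. So $r_i=r(x_i)$, where the function $r$ depends only on the frozen particles. By Lemmas \ref{pencil} and \ref{hardy} and by \eqref{cond},
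\begin{equation}\label{ri}
\E\,r_i\le\E\big[\|r\|_{L^n}\|g_i\|_{L^{n/(n-1)}}\big]\le C\eps(\delta).
\end{equation}

\medskip
$\bullet$ {\em Step 3: The lower bound on the determinant.}
Fix a K\"ahler potential $\varphi$, and write the integrand of Proposition \ref{KR} as $e^{kNY_\varphi}$. Since $\rho_N\le C^N$, Jensen's inequality gives
\begin{equation}\label{Y}
\E(Y_\varphi)_+\le\frac1{kN}\log\big(1+(Ck)^N\big)\to0 .
\end{equation}
On the other hand, $\frac1k\log\|\ell\|_\varphi^2\le m_N+\sup(u_N-\varphi)$, and $\frac1{kN}\log\Gamma_\varphi\to-\cE(\varphi)$ by (A3). By the definition of $r_i$,
\[
Y_\varphi\ge\frac1N\sum_{i=2}^N\big(m_N+(u_N)_\delta(x_i)-r_i\big)-m_N-\sup(u_N-\varphi)-\cE(\varphi)-o(1).
\]
Introduce
\[
Z_{\delta,\varphi}(u,\nu)=\int u_\delta\,d\nu-\sup(u-\varphi)-\cE(\varphi),
\]
which is continuous and bounded on $\cS\times\mathcal P(M)$ by (A1). Since $(u_N)_\delta(x_1)\le0$, the previous inequality implies
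\[
Z_{\delta,\varphi}(u_N,\mu_N)-\frac{m_N}N\le(Y_\varphi)_++\frac1N\sum_{i=2}^Nr_i+o(1).
\]
The $r_i$ do not depend on $\varphi$. So for any finite set $\mathcal A$ of K\"ahler potentials, \eqref{mom}, \eqref{ri} and \eqref{Y} give
\begin{equation}\label{key}
\limsup_N\E\Big(\max_{\varphi\in\mathcal A}Z_{\delta,\varphi}(u_N,\mu_N)-e_N\Big)_+\le C\eps(\delta),
\end{equation}
where $C$ is independent of $\mathcal A$ and $\delta$.

With $\mathcal A=\{0\}$, this shows that $\limsup_N\E(-C_\delta-e_N)_+\le C\eps(\delta)$ for some constant $C_\delta$. Each $e_N$ is integrable, and $e_N\le C$ by \eqref{had}. The sequence $e_N$ is therefore uniformly integrable.

\medskip
$\bullet$ {\em Step 4: The Monge--Amp\`ere equation.}
Pass to the limit in \eqref{key} along the given subsequence. Then let $\mathcal A$ increase to a countable set that is $C^0$-dense among K\"ahler potentials. By (A1) and (A2), every $u\in\cS$ is the decreasing limit of K\"ahler potentials $\varphi_j$, and $\cE(\varphi_j)\downarrow\cE(u)$. Hence $\sup_\varphi Z_{\delta,\varphi}(u,\nu)\ge\int u_\delta\,d\nu-\cE(u)$, and monotone convergence gives
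\[
\E\Big(\int u_\delta\,d\nu-\cE(u)-e\Big)_+\le C\eps(\delta).
\]
In particular $\cE(u)>-\infty$ almost surely. As $\delta\to0$ we have $u_\delta\to u$ in $L^n$, while $\nu\in L^{n/(n-1)}$. Fatou's lemma now gives \eqref{aim}.

Applying \eqref{had} to the same countable set of potentials, we conclude that almost surely
\[
\int u\,d\nu-\cE(u)\le e\le-\cW(\nu)\le\int u\,d\nu-\cE(u).
\]
Thus $e=-\cW(\nu)$ and $u$ is a maximizer. By (A2), $u=\varphi_\nu$.

\medskip
$\bullet$ {\em Final Step: Convergence of the force.}
By symmetry, the left-hand side of \eqref{forcelim} equals $\E[\ind_{\tau\le t}\,\xi(\tau,\mu_N,x_1)\cdot\nabla u_N(x_1)]$. Also by symmetry, $x_1$ has law $\mu_N$ conditionally on $(\tau,\mu_N)$. Since $u$ is a function of $\nu$, it follows that $(\tau,\mu_N,u_N,x_1)$ converges in law to $(\tau,\nu,\varphi_\nu,x)$, where $x$ has conditional law $\nu$.

The map $(u,x)\mapsto\nabla u^\theta(x)$ is continuous on $\cS\times M$, and $\tau$ has no atoms. So \eqref{forcelim} holds with $u_N^\theta$ and $\varphi_\nu^\theta$ in place of $u_N$ and $\varphi_\nu$. This replacement costs at most $C\eps'(\theta)$ on the left by \eqref{mom}. It costs the same on the right, by Lemma \ref{hardy} and $\E I(\nu)\le C$; these also give $\E\int|\nabla u|\,d\nu<\infty$. Letting $\theta\to0$ ends the proof. \qed

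\section{Appendix}

\subsection{Results quoted from complex geometry}\label{facts}
An $\omega$-psh function is locally the sum of a psh function and a smooth one, and satisfies $\omega+dd^cu\ge0$. A general reference for (A1) and (A2) is \cite{GZ}.

\smallskip
\noindent(A1) On any compact K\"ahler manifold, $\cS$ is compact in $W^{1,1}$ and bounded in every $L^p$ with $p<\infty$. Its elements satisfy $\Delta u\ge-C$. If $u_j\to u$ in $\cS$, then Hartogs' lemma gives $\limsup_j\sup_Ku_j\le\sup_Ku$ for compact $K$, and $\sup(u_j-\varphi)\to\sup(u-\varphi)$ for continuous $\varphi$. Every $\omega$-psh function is a decreasing limit of K\"ahler potentials.

\smallskip
\noindent(A2) The functional $\cE$ is nondecreasing and satisfies $\cE(\varphi+c)=\cE(\varphi)+c$. It extends to all $\omega$-psh functions, with values in $[-\infty,\infty)$, and is continuous along decreasing sequences. Let $\nu$ be a probability density in $L^p$, $p>1$. Then $\MA(\varphi_\nu)=\nu$ has a unique bounded solution in $\cS$. This solution is H\"older continuous, with a norm controlled by $\|\nu\|_{L^p}$ \cite{Ko}. It is the only maximizer in $\cS$ of $\cE(u)-\int u\,d\nu$, and the maximum is $\cW(\nu)$ \cite{BBGZ,Di}.

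\smallskip
\noindent(A3) Let $\varphi$ be a K\"ahler potential. Then $-\frac1{kN}\log\Gamma_\varphi\to\cE(\varphi)$ \cite[Theorem A]{BB}. Any $\|\cdot\|_\varphi$-orthonormal basis $(\tilde s_a)$ satisfies $\sum_a\|\tilde s_a(x)\|^2\le C_\varphi k^ne^{k\varphi(x)}$ \cite{Ze}.

\smallskip
\noindent(A4) If $\log\nu\in W^{1,p}$ with $p>2n$, then $\|\varphi_\nu\|_{W^{3,p}}$ is controlled by $\|\log\nu\|_{W^{1,p}}$ \cite{CH}. If $\omega_\varphi^n=e^f\omega^n$ with $\varphi$ a K\"ahler potential and $S=\tr_\omega\omega_\varphi$, the Aubin--Yau inequality \cite{Au,Yau} reads
\[
\tr_{\omega_\varphi}dd^c\log S\ge\frac{\tr_\omega dd^cf-B}{S}-B\,\tr_{\omega_\varphi}\omega ,
\]
where $B$ depends only on $(M,\omega)$.

\subsection{Global existence for the limit equation}

\begin{Prop}\label{global}
For every smooth positive probability density $\br^0$, equation \eqref{MF} has a unique global smooth positive solution. For some $C,c>0$,
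\[
H(\br(t)|\br_\infty)\le F(\br(t))-F(\br_\infty)\le Ce^{-ct}.
\]
\end{Prop}

\begin{proof}
By (A4), Schauder estimates and the inverse function theorem, the map $\br\mapsto\bp$ is smooth from positive probability densities in $C^{1,\alpha}$ to $C^{3,\alpha}$. It is bounded and Lipschitz on sets where $\|\log\br\|_{C^{1,\alpha}}$ is bounded. So \eqref{MF} is a semilinear heat equation whose nonlinearity maps $C^{1,\alpha}$ to $C^\alpha$. It has a unique maximal solution, which is smooth and continues as long as $\|\log\br\|_{C^{1,\alpha}}$ stays bounded. We bound this norm on any finite interval of existence. Put $f=\log\br$ and $S=\tr_\omega\omega_{\bp}$.

\smallskip
\emph{Upper bound.} The arithmetic-geometric mean inequality gives $S\ge n\br^{1/n}$. At a maximum point of $\br$ we thus have $\partial_t\br\le\br\,(C-c\br^{1/n})$. So $\br\le C$, and by (A2) $\|\bp\|_{C^{\alpha_0}}\le C$ for some $\alpha_0>0$. Both bounds are uniform in time.

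\smallskip
\emph{Lower bound.} We have
\[
\partial_tf=\Delta a+|\nabla a|^2+\nabla a\cdot\nabla(\beta\bp-V)\ge\Delta a-C-C|\nabla\bp|^2 .
\]
With $\tilde\varphi=\bp-\inf\bp$, we also have $|\nabla\bp|^2=\frac12\Delta(\tilde\varphi^2)-\tilde\varphi\Delta\bp\le\frac12\Delta(\tilde\varphi^2)+C$. Hence $(\partial_t-\Delta)f\ge-\Delta\Phi-C$, where $\Phi=\beta\bp-V+C\tilde\varphi^2$ is bounded in $C^{\alpha_0}(M)$. Since $\|\Delta e^{\theta\Delta}\Phi\|_\infty\le C\theta^{\alpha_0/2-1}$, Duhamel's formula gives $f\ge-C_T$.

\smallskip
\emph{Second derivatives.} By (A4), the function $h=\log S-(B+1)\bp$ satisfies
\[
\tr_{\omega_{\bp}}dd^ch\ge\tr_{\omega_{\bp}}\omega-C-C\,\frac{|\Delta f|}S,\qquad \tr_{\omega_{\bp}}\omega\ge c\,S^{1/(n-1)} .
\]
Multiply the first inequality by $e^{ph}$, with $p>1$ large, and integrate against $\omega_{\bp}^n$. The left-hand side becomes nonpositive. With $q=p+\frac1{n-1}$ and $s=\frac{n-1}n\,q$, we get $\int S^q\le C\int(S^p+S^{p-1}|\Delta f|)$. Young's inequality then gives
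\begin{equation}\label{Sq}
\int S^q\le C+C\int|\Delta f|^s .
\end{equation}

On $[0,t]\times M$, set $P=\|\partial_t\br\|_{L^s}+\|\br\|_{L^s_tW^{2,s}_x}$ and $Q=1+\|S\|_{L^s}$. The Calder\'on--Zygmund inequality gives $\|\bp\|_{L^s_tW^{2,s}_x}\le CQ$. We apply the Gagliardo--Nirenberg inequality $\|\nabla g\|_{L^{2s}}^2\le C\|g\|_\infty\|g\|_{W^{2,s}}$ to $\br$ and $\bp$. Maximal regularity for the heat equation then yields $P\le C(Q+P^{1/2}Q^{1/2})$, so $P\le CQ$. The same inequality gives $\|\Delta f\|_{L^s}\le CP\le CQ$.

Integrating \eqref{Sq} in time, we find $\iint S^q\le C+C\iint S^s$. As $s<q$, this bounds $Q$, and hence $P$. For $s>2n+2$, the parabolic Sobolev embedding bounds $\br$ in $C^{1,\alpha}(M)$ for some $\alpha>0$. The solution is therefore global.

\smallskip
\emph{Large times.} Let $\hat\rho$ be the probability density proportional to $e^{\beta\bp-V}$. Then $\frac d{dt}F(\br)=-\int\br\,|\nabla\log(\br/\hat\rho)|^2$. Since $\bp$ is bounded uniformly in time, $\hat\rho$ satisfies a logarithmic Sobolev inequality with a uniform constant, by the Holley--Stroock lemma. So $\frac d{dt}F(\br)\le-cH(\br|\hat\rho)$.

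For any $\nu$, the definitions give
\[
F(\nu)-F(\br)=H(\nu|\hat\rho)-H(\br|\hat\rho)+\beta\,\cW(\nu|\br).
\]
Taking $\nu=\br_\infty$ shows that $F(\br)-F(\br_\infty)\le H(\br|\hat\rho)$, and the exponential decay follows. The same identity, written at the stationary solution and with $\nu=\br(t)$, gives $F(\br(t))-F(\br_\infty)\ge H(\br(t)|\br_\infty)$.
\end{proof}

\section*{Conclusion}
The modulated free energy of \cite{BJW} does not depend on the interaction being a sum over pairs. For the determinant \eqref{UN}, it reduces the mean field limit to the identification of the force under a Fisher information bound. The Kac--Rice estimate of Section \ref{sec3} provides that identification. Several questions remain open.
\begin{itemize}
\item What is the rate in $N$? Our argument uses compactness in Lemma \ref{pencil} and in the passage to the limit.
\item Does the limit hold for $\beta<0$, in particular for $\beta=-1$ on Fano manifolds? This is the analogue of the attractive case of \cite{BJW}. The proof of the Fisher information bound in \eqref{apriori} uses $\beta>0$.
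\item Can the noise vanish with $N$? Proposition \ref{force} needs each particle to remain spread out when all the others are fixed.
\end{itemize}

\end{document}
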